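\documentclass[11pt]{amsart}
\usepackage{amsthm,amssymb,amsmath,url}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\J}{\mathcal{J}}

\title[Katok's entropy conjecture]{Katok's entropy conjecture for three-manifolds and for pinched manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Katok's entropy conjecture for all closed negatively curved three-manifolds, and for strictly $4/9$-pinched manifolds of every dimension. The proof compares the Liouville current with the Bowen--Margulis current. If they agree, a finite-dimensional pairing between the two ends of a geodesic degenerates, and a dimension count leads to smoothness of the horospherical foliations.
\end{abstract}

\maketitle

\section{Introduction}
The purpose of this paper is to prove Katok's entropy conjecture in dimension three, and under a pinching assumption in all higher dimensions.

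\begin{theorem}\label{main}
Let $M$ be a closed connected $C^\infty$ Riemannian manifold of dimension $n\geq 3$ and negative sectional curvature. Assume that either
\begin{enumerate}
\item[(a)] $n=3$, or
\item[(b)] the sectional curvatures lie in $[-\kappa^2,-1]$ for some $\kappa<3/2$.
\end{enumerate}
If the Liouville measure has maximal entropy for the geodesic flow, then $M$ has constant curvature.
\end{theorem}

Equivalently, for such $M$ the Patterson--Sullivan measure on the sphere at infinity is singular with respect to the visual measure unless the curvature is constant. The conjecture, for which see \cite{Katok} and \cite{BurnsKatok}, asserts that the Liouville measure has maximal entropy only for locally symmetric spaces. Case (a) involves no pinching, genericity or closeness to a hyperbolic metric. We do not settle the conjecture for unpinched metrics in dimension $n\geq4$. There we show only that maximal entropy forces a resonance $\lambda_i+\lambda_j=\lambda_k+\lambda_l$, with $\{i,j\}\neq\{k,l\}$, among the positive Lyapunov exponents of the Liouville measure.

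\subsection*{History}
Katok \cite{Katok} proved the conjecture for surfaces, and for metrics conformal to a locally symmetric one. The result for surfaces was extended to contact Anosov flows with three-dimensional phase space by Foulon \cite{Foulon}, and to volume preserving ones by De Simoi--Leguil--Vinhage--Yang \cite{DLVY}. In case (a) above, the phase space has dimension five.

The other results we know of in higher dimension are local. Flaminio \cite{Flaminio} treated deformations of a metric of constant curvature, and Humbert \cite{Humbert} proved the conjecture in a neighborhood of real and complex hyperbolic metrics.

A parallel line of work concerns manifolds with smooth horospherical foliations. After results of Kanai \cite{Kanai} and Feres--Katok \cite{FeresKatok} under pinching, these were shown to be locally symmetric by Benoist--Foulon--Labourie \cite{BFL} and Besson--Courtois--Gallot \cite{BCG}. Like Foulon, we reduce the conjecture to this smoothness.

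Our starting point is the recent solution of the singularity conjecture for random walks on Fuchsian groups by Kosenko--Tiozzo \cite{KT} (see B\'enard \cite{Benard} for an independent proof, and Bogachev \cite{Bogachev} for higher dimensions). They use ergodicity to identify two geodesic currents, factor one of them as a pairing between data attached to the two endpoints, and show that the two currents have different ranks. We follow this scheme, with jets of horospheres in place of Martin kernels.

The study of smooth relations among jets is in the spirit of Gromov \cite{Gromov}. The use of normal forms to analyze the stable bundle along unstable leaves goes back to Tsujii--Zhang \cite{TZ} and Eskin--Potrie--Zhang \cite{EPZ}.

\subsection*{Idea of the proof}
Let $d=n-1$. There are three steps.
\begin{enumerate}
\item The Liouville current is the pairing of a volume element on the stable horosphere with one on the unstable horosphere. If it is proportional to the Bowen--Margulis current, these can be normalized to $d$-vectors $\sigma$ and $\tau$, smooth along stable and unstable leaves respectively, with
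$$\langle\sigma,\tau\rangle=1.$$
\item Along an unstable leaf, $E^s$ is a priori only H\"older. The directions in which it fails to be smooth form a space $B$ of symmetric $d\times d$ matrices, and reversing time gives a space $\check B$ of the same dimension. We show that the identity in (1) forces
$$\operatorname{tr}(v\check v)=0\qquad\text{for all }v\in B,\ \check v\in\check B.$$
If $d=2$, it follows that $\dim B\leq1$.
\item If $B=0$, the foliations are smooth. If $d=2$ and $\dim B=1$, invariance of volume shows that horospheres vary smoothly along a family of curves in the sphere at infinity. Since $S^2$ has no foliation by curves, two translates of this family cross, and this again gives smoothness. In the pinched case we use an irreducibility argument instead.
\end{enumerate}

\subsection*{AI disclosure}
This paper, including its proofs, was produced by the AI system Claude. It has not been checked by a human referee.

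\section{Boundary currents}

Until Lemma \ref{curves}, $M$ is any closed negatively curved manifold of dimension $n=d+1\geq 3$. Passing to a double cover, we assume that it is orientable. Write $M=X/\Gamma$ with $X$ simply connected. Let $\phi_t$ be the geodesic flow, $h$ its topological entropy and $\alpha$ the contact form. We fix $a>0$ such that $d\phi_t|_{E^s}$ and $d\phi_{-t}|_{E^u}$ have norm $O(e^{-2at})$ for $t\geq0$. ``Almost every'' refers to the Liouville measure, whose positive Lyapunov exponents are $\lambda_1\leq\dots\leq\lambda_d$.

The space $\G=\partial X\times\partial X\setminus\Delta$ of oriented geodesics is the quotient of $SX$ by the flow. It is a smooth manifold with symplectic form $\omega=d\alpha$. Geodesics with a common forward endpoint form a \emph{stable leaf} $W^s$, and those with a common backward endpoint form an \emph{unstable leaf} $W^u$. These leaves are Lagrangian, and we identify their tangent spaces with $E^s$ and $E^u$. The forward endpoint identifies each unstable leaf with the complement of a point in $\partial X$. The resulting maps between unstable leaves are the \emph{stable holonomies}.

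We use the same letter for a unit vector and its geodesic, and we regard $\Gamma$-invariant objects on $\G$ as flow-invariant objects over $SM$.

A continuous function is \emph{uniformly smooth} along a foliation if its leafwise derivatives of all orders exist and are locally bounded. By interpolation these derivatives are continuous, and they are H\"older if the function and the foliation are. The stable and unstable foliations are H\"older, have uniformly smooth leaves, and are absolutely continuous with continuous positive Jacobians. The flow is mixing. For these and other standard facts see \cite{FH}. We also use two theorems.
\begin{enumerate}
\item[(J)] (Journ\'e \cite{Journe}.) A function which is uniformly smooth along two transverse continuous foliations of complementary dimensions, with uniformly smooth leaves, is $C^\infty$.
\item[(R)] (\cite{BFL}, \cite{BCG}.) If $E^s$ and $E^u$ are $C^\infty$ subbundles of $TSM$, then $M$ is locally symmetric.
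\end{enumerate}
For (R) it is enough that the stable foliation of $\G$ be smooth. Indeed, $E^s$ is the intersection of the weak stable bundle with $\ker\alpha$, and the flip $x\mapsto-x$ exchanges $E^s$ and $E^u$.

\begin{lemma}\label{currents}
The Liouville measure has maximal entropy if and only if the visual and Patterson--Sullivan measures are not mutually singular. In this case there are H\"older sections $\sigma$ of $\Lambda^dE^s$ and $\tau$ of $\Lambda^dE^u$, uniformly smooth along weak stable and weak unstable leaves respectively, such that $d\phi_t\,\sigma=e^{-ht}\sigma$, $d\phi_t\,\tau=e^{ht}\tau$, and
\begin{equation}\label{pairing}
\langle\sigma,\tau\rangle:=\omega^d(\sigma\wedge\tau)=1.
\end{equation}
The flip exchanges $\sigma$ and $\tau$ up to constant factors.
\end{lemma}

\begin{proof}
The Liouville and Bowen--Margulis currents are equivalent to the squares of the visual and Patterson--Sullivan measures \cite{Kaimanovich}. Both boundary measures are quasi-invariant and ergodic, so they are singular or equivalent. By ergodicity of the flow, they are equivalent exactly when the currents are proportional. This proves the first claim.

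Let $\tau_0$ be a continuous unit section of $\Lambda^dE^u$ and let $\psi$ be its infinitesimal rate of expansion. The Liouville measure is the equilibrium state of $-\psi$, which has pressure zero. If it has maximal entropy, then $\psi-h$ is the derivative along the flow of a H\"older function $f$. Set $\tau:=e^f\tau_0$. On a strong unstable leaf
$$f(y)-f(x)=\int_0^\infty\big(\psi(\phi_{-t}y)-\psi(\phi_{-t}x)\big)\,dt,$$
and all leafwise derivatives of the integrand decay exponentially. So $\tau$ has the stated regularity. Let $\sigma$ be its image under the flip. Then $\langle\sigma,\tau\rangle$ is continuous, invariant and nonzero, hence constant, and we rescale $\sigma$.
\end{proof}

\emph{From now on we assume that the Liouville measure has maximal entropy.}

Consider the nonzero $d$-vectors $\zeta$ which span a Lagrangian subspace of $\ker\alpha$, and identify $\zeta$ with $e^{ht}d\phi_t\zeta$. This gives a smooth fiber bundle $\V\to\G$, of which $\sigma$ is a section. Likewise $\tau$ is a section of the bundle $\check\V$ defined using $e^{-ht}$, and $\langle\cdot,\cdot\rangle$ is a smooth pairing of $\V$ with $\check\V$. A check will always denote the object obtained by reversing time.

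An \emph{adapted chart} for an unstable leaf $W$ is a small transversal to the flow, with Darboux coordinates $(u,s)\in\R^d\times\R^d$ in which $W=\{s=0\}$. Any local coordinates on $W$ extend to an adapted chart. In it, the elements of $\V$ transverse to the planes $\{s=\text{const}\}$ are
$$\rho\,\bigwedge_{i=1}^d\Big(\partial_{s_i}+\sum_lA_{li}\,\partial_{u_l}\Big),\qquad \rho\neq0,\quad A\text{ symmetric}.$$
The restriction of $\sigma$ to the stable leaf through $(u,0)$ is a submanifold of $\V$, namely the graph of a map
\begin{equation}\label{graph}
s\mapsto\big(U(u,s),A(u,s),\rho(u,s)\big),\qquad U(u,0)=u,\quad A=\partial_sU.
\end{equation}
For each $x\in SM$ we fix an adapted chart centered at $x$, depending measurably on $x$ and with uniform $C^r$ bounds for every $r$. Norms and distances near $x$ are measured in this chart.

\begin{lemma}\label{jacobian}
Let $\theta(u,s)$ be the integral of $\alpha$ along the path $r\mapsto(U(u,rs),rs)$, $0\leq r\leq1$, and let $J(u,s):=e^{h\theta(u,s)}\rho(u,0)/\rho(u,s)$. Then for every test function $\varphi$ and all small $s$,
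\begin{equation}\label{volume}
\int\varphi(U(u,s))\,J(u,s)\,du=\int\varphi(u)\,du.
\end{equation}
\end{lemma}

\begin{proof}
The Jacobian of the strong stable holonomy between two transversals is the limit, as $t\to\infty$, of the ratio of the Jacobians of $\phi_t$ on them. We may compute it with the continuous $(d+1)$-form $\iota_\sigma(\alpha\wedge\omega^d)$. The flow multiplies this form by exactly $e^{ht}$, so the holonomy preserves the associated measure.

On the transversal $\{\phi_t(U,s)\}$, with $s$ fixed, this measure is a constant multiple of $e^{ht}\rho\,dU\,dt$. Since $\alpha$ vanishes on $E^s$, the holonomy from the transversal $s=0$ is $(u,t)\mapsto(U(u,s),t-\theta(u,s))$. Hence $u\mapsto U(u,s)$ has Jacobian $J$.
\end{proof}

\section{Jets and relations}

Fix an unstable leaf $W$. For $k\geq0$, let $\J_k$ be the manifold of $k$-jets, at points over $W$, of submanifolds of $\V$ which in adapted charts are graphs of maps $s\mapsto(U,A,\rho)$. In a chart, a point $p\in\J_k$ is a polynomial map of degree at most $k$, and we denote its graph by $P(p)$. The Taylor polynomials of \eqref{graph} at $s=0$ define a H\"older section
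$$j_k:W\to\J_k.$$
We also set $\J_{-1}:=W$ and $j_{-1}:=\mathrm{id}$.

A \emph{relation} at $x\in W$ is a germ at $j_k(x)$ of a $C^\infty$ function $F$ on $\J_k$ such that $F\circ j_k=0$ near $x$. Define
$$T_k(x):=\bigcap_F\ker dF\subseteq T_{j_k(x)}\J_k,$$
where $F$ runs over all relations at $x$. For $k\leq N$, the projection $\J_N\to\J_k$ maps $T_N(x)$ into $T_k(x)$. We set
$$B_k(x):=\ker\big(T_k(x)\to T_{k-1}(x)\big),\qquad B(x):=B_0(x).$$
By \eqref{pairing}, $\rho(u,0)$ is a smooth function of $u$. So a vector in $B(x)$ has only an $A$-component, and $B(x)$ is a subspace of $S^2(T_x\G/E^s)\cong S^2E^u_x$.

All these spaces are invariant under the flow. The subsets of $SM$ that we consider are built from sets defined by the existence of smooth functions satisfying Borel conditions. Such sets are analytic, hence measurable, and relations can be chosen measurably in $x$ by the Jankov--von Neumann theorem.

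\begin{lemma}\label{descent}
Let $-1\leq k\leq N$. Suppose that, near $x\in W$, the dimension of $T_N$ and the rank of $\pi:T_N\to T_k$ are constant, and that $T_N\to TW$ is onto. Then, near $x$:
\begin{enumerate}
\item $T_N$ is a smooth function of $j_N$, and $\pi$ is onto;
\item if $g$ is a smooth function on $\J_N$ and $dg$ vanishes on $\ker\pi$ at all points near $x$, then $g\circ j_N$ is a smooth function of $j_k$.
\end{enumerate}
The hypotheses hold on an open dense subset of $W$.
\end{lemma}

\begin{proof}
Let $S$ be the image under $j_N$ of a small closed ball around $x$. A maximal set of relations with independent differentials cuts out a submanifold $Y\supseteq S$ of dimension $\dim T_N(x)$. In particular $\dim T_N$ is upper semicontinuous on $W$. If it is constant, then $T_N=TY$ along $S$. In that case a smooth function on $Y$ which vanishes on $S$ has zero differential on $S$, after shrinking the ball. Repeating this, all its derivatives vanish on $S$.

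Choose coordinates $(z,z')$ on $Y$ such that the functions $z$ come from $\J_k$, include coordinates on $W$, and are as many as the rank of $\pi$. Along $S$, the vectors $\partial_{z'}$ span $\ker\pi$. If $g$ is as in (2), then $\partial_{z'}g$ vanishes on $S$ with all its derivatives. So the Taylor series of $g$ at points of $S$ involve only $z$.

On $S$, the coordinate $z'$ is a H\"older function of $z$. Therefore Taylor's formula, applied at arbitrarily high order, shows that the derivatives $\partial_z^\gamma g|_S$ form a $C^\infty$ Whitney field on $z(S)$. By Whitney's extension theorem, $g=G(z)$ on $S$ with $G$ smooth. This proves (2). Taking for $g$ the coordinates of $\J_k$, we see that the image of $j_k$ lies in a smooth graph over $z$. Hence $\dim T_k\leq\operatorname{rank}\pi$, which completes (1).

Finally, $\dim T_N$ is locally constant on an open dense set. There, the points at which $T_N\to TW$ is not onto form a closed set of critical values of $Y\to W$, which is nowhere dense by Sard's theorem. The rank of $\pi$ is lower semicontinuous there, so it too is locally constant on an open dense set.
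\end{proof}

\begin{lemma}\label{typical}
For almost every $x$, on the whole leaf $W^u(x)$ all the dimensions $\dim T_N$ are constant and all the maps $T_N\to T_k$ are onto.
\end{lemma}

\begin{proof}
By Lemma \ref{descent} and absolute continuity, $T_N\to T_k$ is onto on a set of positive measure. By ergodicity it is onto almost everywhere, and $\dim T_N$ is almost everywhere equal to a constant $r_N$.

On almost every leaf, semicontinuity gives $\dim T_N\geq r_N$ everywhere, with equality on an open set. On this set $T_N$ is continuous. So, for given $N$ and $k$, almost every point has a neighborhood in its unstable leaf on which the conclusion holds. Almost every backward orbit returns infinitely often to a set where this neighborhood has a definite size, and the forward images of these neighborhoods exhaust $W^u(x)$.
\end{proof}

We call an unstable leaf \emph{typical} if it satisfies Lemma \ref{typical} and if almost all of its points satisfy the almost everywhere statements proved below.

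The next lemma says that approximate relations are almost as good as exact ones. The main point is that the exponent $\chi$ does not depend on $N$. We write $W^u_\delta(x)$ for the ball of radius $\delta$ in $W^u(x)$.

\begin{lemma}\label{markov}
For each $k\geq0$ there is $\chi>0$ with the following property. For almost every $x$, every $N\geq k+2$ and every $v\in T_k(x)$, there are a lift $\tilde v\in T_N(x)$ of $v$ and a constant $C$ such that
\begin{equation}\label{markov-eq}
|dF(\tilde v)|\leq C\delta^{-\chi}\Big(\sup_{W^u_\delta(x)}|F\circ j_N|+\delta^N\|F\|_{C^N}\Big)
\end{equation}
for all small $\delta>0$ and all smooth $F$ on a fixed neighborhood of $j_N(x)$.
\end{lemma}

\begin{proof}
The image of $j_N$ lies in the smooth hypersurface $Z\subset\J_N$ defined by $\langle\cdot,\tau\rangle=1$. The tangent space of $Z$ at $j_N(x)$ has an invariant filtration with quotients
$$E^u,\qquad S^2E^u,\qquad S^i(E^s)^*\otimes Q\quad(1\leq i\leq N,\ Q=\R,\ E^u,\ S^2E^u),$$
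and $(E^s)^*\cong E^u$. So the change of chart from $\phi_tx$ to $x$ contracts a ball of uniform size in $Z$ by a factor $O(e^{-at})$.

We apply the normal form theorem of Kalinin--Sadovskaya \cite[Theorem 2.3 and Corollary 2.4]{KS17}. It says that a measurable family of $C^\infty$ contractions with uniform bounds, over an ergodic base, becomes polynomial in a measurable family of $C^\infty$ charts, and that all compositions along orbits have bounded degree. Thus there are an integer $D$ and charts $H_y$ of $Z$ centered at $j_N(y)$ with the following property. For almost every $y$ and all integers $t\geq0$, the map $H_{\phi_{-t}y}\circ H_y^{-1}$ is a polynomial of degree at most $D$, on a ball which does not depend on $t$. Choose $r(y)>0$ so that $H_y\circ j_N$ maps $W^u_{r(y)}(y)$ into this ball.

If $Q$ is a polynomial and $Q\circ H_y\circ j_N$ vanishes on $W^u_{r(y)}(y)$, then $d(Q\circ H_y)$ vanishes on $T_N(y)$. Polynomials of degree at most $ND$ form a finite-dimensional space. Hence for such polynomials
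\begin{equation}\label{finite}
|d(Q\circ H_y)(w)|\leq C(y)\,|w|\sup_{W^u_{r(y)}(y)}|Q\circ H_y\circ j_N|\qquad\text{for all }w\in T_N(y).
\end{equation}
Fix a set $K$ of positive measure on which $C(y)$ is bounded.

Let $\Lambda>0$ exceed all Lyapunov exponents on $T\J_k$. The Oseledets subspaces of $T_N$ with exponent at least $\Lambda$ map to zero in $T_k$. By Lemma \ref{typical}, $v$ therefore has a lift $\tilde v$ whose norm at $\phi_tx$ is $O(e^{\Lambda t})$.

By the ergodic theorem, for every small $\delta$ there is an integer $t$ with $y:=\phi_tx\in K$ and $\delta^3\leq e^{-at}\leq\delta^2$. Let $F_0$ be the Taylor polynomial of $F\circ H_x^{-1}$ of degree $N-1$, and apply \eqref{finite} to $Q=F_0\circ H_x\circ H_y^{-1}$ and $w=\tilde v$. In the chart at $x$, the set $W^u_{r(y)}(y)$ and its image under $j_N$ have diameter at most $\delta$. So the Taylor remainder on this set is $O(\delta^N\|F\|_{C^N})$. This gives \eqref{markov-eq} with $\chi=3\Lambda/a$.
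\end{proof}

\section{The dimension count}

Reversing time, we obtain jets $\check j_k$ of $\tau$ along stable leaves and a subspace $\check B(x)\subseteq S^2E^s_x$. We view $v\in S^2E^u$ as a map $E^s\to E^u$, and $\check v\in S^2E^s$ as a map $E^u\to E^s$. Then $\operatorname{tr}(v\check v)$ is an invariant perfect pairing.

\begin{lemma}\label{orthogonal}
For almost every $x$, we have $\operatorname{tr}(v\check v)=0$ for all $v\in B(x)$ and $\check v\in\check B(x)$. Consequently
$$\dim B\leq d(d+1)/4,$$
and $B=0$ if the numbers $\lambda_i+\lambda_j$, $i\leq j$, are pairwise distinct.
\end{lemma}

\begin{proof}
Let $\chi$ be given by Lemma \ref{markov} for $k=0$, and fix $N>2\chi+2$. For jets $p$ near $j_N(x)$ and $q$ near $\check j_N(x)$, the projections to $\G$ of $P(p)\subset\V$ and $P(q)\subset\check\V$ meet transversally at one point near $x$. Let $\sigma_{p,q}$ and $\tau_{p,q}$ be the points of $P(p)$ and $P(q)$ above it, and consider the smooth function
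$$\Phi(p,q):=\langle\sigma_{p,q},\tau_{p,q}\rangle-1.$$

If $y\in W^u_\delta(x)$ and $z\in W^s_\delta(x)$, then $W^s(y)$ meets $W^u(z)$ within distance $O(\delta)$ of $x$. By Taylor's formula and \eqref{pairing},
$$\Phi(j_N(y),\check j_N(z))=O(\delta^N).$$
Let $V$ and $\check V$ be the lifts of $v$ and $\check v$ given by Lemma \ref{markov} and by its time reversal. Applying \eqref{markov-eq} in the first variable gives
$$\partial_V\Phi(j_N(x),\check j_N(z))=O(\delta^{N-\chi})\qquad\text{for }z\in W^s_\delta(x).$$
Applying it in the second variable gives $\partial_{\check V}\partial_V\Phi=O(\delta^{N-2\chi})$ at $(j_N(x),\check j_N(x))$. So this mixed derivative is zero.

The vectors $V$ and $\check V$ are tangent to the fibers over $x$. If $p$ and $q$ both lie over $x$, then the intersection point is $x$, and $\Phi+1$ is the pairing of their $0$-jets. Since
$$\big\langle\Lambda^d(I+\varepsilon v)\,\sigma,\ \Lambda^d(I+\varepsilon'\check v)\,\tau\big\rangle=\det(I-\varepsilon\varepsilon'v\check v),$$
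the mixed derivative equals $-\operatorname{tr}(v\check v)$. This proves the first claim.

The flip preserves the Liouville measure, reverses time and takes $B$ to $\check B$. So $B$ and $\check B$ have equal dimensions and opposite Lyapunov exponents. Orthogonality gives $2\dim B\leq d(d+1)/2$. If $S^2E^u$ has simple Lyapunov spectrum, then $B$ and $\check B$ are sums of Oseledets lines. Lines with opposite exponents pair nontrivially, so $B=0$.
\end{proof}

Next we show that $B$ controls the higher jets. An element of $B_k(x)$ is a homogeneous polynomial map $s\mapsto(\dot U(s),\dot A(s),\dot\rho(s))$ of degree $k$.

\begin{lemma}\label{prolong}
\
\begin{enumerate}
\item At every point $x$ of a typical leaf, every element of $B_k(x)$ satisfies $\dot U=0$, $\dot\rho=0$ and $\dot A(s)\in B(x)$ for all $s$.
\item On sets of measure arbitrarily close to $1$, the subspace $B\subseteq S^2(T\G/E^s)$ is Lipschitz along local strong stable leaves.
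\end{enumerate}
\end{lemma}

\begin{proof}
For $y\in SM$ choose a finite tuple $G_y$ of relations for $j_0$ at $y$, with $\ker dG_y=T_0(y)$. By Lusin's theorem there are compact sets $K$, of measure arbitrarily close to $1$, on which $G_y$ is defined on a ball of fixed size and depends continuously on $y$ in the $C^\infty$ topology. We may assume that $\dim B$ is constant on $K$. Almost every $x\in K$ is a density point of $K$ in its strong stable leaf.

Fix such an $x$ and $v\in B_k(x)$, where $k\geq0$. The $U$-component of $v$ vanishes. For $k=0$ this is the definition, and for $k\geq1$ it follows from the relation $\partial_sU=A$. Let $\tilde v\in T_N(x)$ be the lift from Lemma \ref{markov}, with $N>\chi+k+2$.

Let $y\in K$ be a nearby point on the strong stable leaf of $x$. Let $s$ be its second coordinate in the chart at $x$, and put $\delta:=|s|$. For $p$ near $j_N(x)$, let $E_y(p)$ be the point of $P(p)$ lying over $W^u(y)$. The maps $E_y$ satisfy uniform $C^r$ bounds. By Taylor's formula, $G_y\circ E_y\circ j_N=O(\delta^N)$ on $W^u_\delta(x)$. So \eqref{markov-eq} gives
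$$d(G_y\circ E_y)(\tilde v)=O(\delta^{k+1}).$$
The vector $\tilde v$ changes the value of the polynomial at $s$ by $v(s)+O(\delta^{k+1})$. As $\dot U=0$, it moves the intersection with $W^u(y)$ by only $O(\delta^{k+1})$. Hence $dE_y(\tilde v)=v(s)+O(\delta^{k+1})$, and
\begin{equation}\label{transport}
dG_y(v(s))=O(|s|^{k+1}).
\end{equation}

Divide by $|s|^k$ and let $y\to x$ in $K$. Since $x$ is a density point, $s/|s|$ can be made to converge to any unit vector $e$. We find that the vertical vector $v(e)$ lies in $T_0(x)$, hence in $B(x)$. This proves (1) almost everywhere, and by continuity on all of a typical leaf.

For $k=0$, \eqref{transport} says that each $v\in B(x)$ lies within $O(|s|)$ of $B(y)$. Shrinking $K$ slightly to make the constant uniform gives (2).
\end{proof}

\section{Smooth curves}

Write $(w,y)\in\R\times\R^{d-1}$. We call a continuous function of $(w,y)$ \emph{horizontally smooth} if its $w$-derivatives of all orders exist and are locally bounded. Let $\Delta_\delta$ be the difference operator in $w$ with step $\delta$. Recall that, for a non-integer $r\in(0,m)$, a bounded continuous function $f$ is locally $C^r$ in $w$ if and only if $\Delta^m_\delta f=O(\delta^r)$ locally, with comparable bounds.

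The following lemma moves smoothness from one unstable leaf to all the others. The proof loses a fixed proportion of the derivatives, which is harmless in the $C^\infty$ category. This is why no pinching is needed.

\begin{lemma}\label{propagate}
Let $c$ be a map from an open subset of $\R^d$ to an unstable leaf $W$, such that $j_k\circ c$ is horizontally smooth for every $k$. Let $c'$ be the composition of $c$ with the stable holonomy to another unstable leaf $W'$. Then every $j_k\circ c'$ is horizontally smooth where it is defined, with bounds that are locally uniform in $W'$.
\end{lemma}

\begin{proof}
Fix $(w_0,y)$ and drop $y$ from the notation. Represent $c(w_0)$ and $c'(w_0)$ by unit vectors $x$ and $x'$ on the same strong stable leaf. Let $N>m>k\geq1$, and let $t$ be large. Implied constants may depend on $N,m,k$, but not on $t$, and they are locally uniform in $w_0$, $y$ and $W'$.

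Derivatives of $\phi_{\pm t}$ of order $r$ are $O(e^{b_0rt})$, where $b_0$ depends only on $M$. By the chain rule and the implicit function theorem, there is $b$, also depending only on $M$, with the following property. Suppose that a one-parameter family of graphs has bounded derivatives up to order $r$ in one of the charts at $x$ and $\phi_tx$. Then its derivatives of order $r$ in the other chart are $O(e^{brt})$, at points where its $1$-jet is within $e^{-bt}$ of $j_1(x)$. The same holds near $j_1(x')$ for the charts at $x'$ and $\phi_tx$, because $\phi_tx'$ is close to $\phi_tx$.

Let $p(w)$ be the jet $j_N(c(w))$ in the chart at $\phi_tx$, for $|w-w_0|\leq e^{-2bt}$. The estimate above gives $p^{(N)}=O(e^{2bNt})$. We also have $p=O(1)$, because $\sigma$ is uniformly smooth along stable leaves. Interpolating,
\begin{equation}\label{interpolate}
p^{(r)}=O(e^{2brt})\qquad\text{for }0\leq r\leq N.
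\end{equation}

Let $f(w)$ be the $k$-jet of $P(p(w))$ at the point over $W'$, written in the chart at $x'$. Put $\delta:=e^{-8bt}$ and let $|w-w_0|\leq m\delta$. By \eqref{interpolate}, the family $P(p(w))$ has bounded derivatives up to order $N$ in the variable $e^{2bt}w$. For $N\geq k+m$ we get
$$f^{(m)}=O(e^{b(k+m)t+2bmt})=O(e^{4bmt}).$$
In the chart at $\phi_tx$, the points $c(w)$ and $c'(w)$ are at distance $O(e^{-at})$. So Taylor's formula gives
$$f(w)-j_k(c'(w))=O(e^{b(k+1)t-a(N-k)t}).$$
For $N$ large, these two estimates give $\Delta^m_\delta(j_k\circ c')(w_0)=O(\delta^{m/2})$. Since $m$ is arbitrary, the lemma follows.
\end{proof}

\begin{lemma}\label{open}
If all the $j_k$ are smooth on a common nonempty open subset $O$ of an unstable leaf, then $M$ is locally symmetric. In particular, this is the case if $B=0$ almost everywhere.
\end{lemma}

\begin{proof}
Apply Lemma \ref{propagate} to each coordinate direction in $O$. A function with locally bounded derivatives of all orders in each variable is smooth. So the holonomy $c'$ from $O$ to any unstable leaf $W'$ is smooth, and so is $j_0\circ c'$, locally uniformly in $W'$. As $c'$ has a continuous positive Jacobian, it is a diffeomorphism onto its image.

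Hence $E^s$ is uniformly smooth along unstable leaves, as well as along stable ones, on the set of geodesics with forward endpoint in $O$. By (J) it is smooth there. Since $\Gamma$ acts minimally on $\partial X$, the translates of this set cover $\G$, and (R) applies.

If $B=0$, then on a typical leaf $W$ we have $B_k=0$ for all $k$, by Lemma \ref{prolong}. So $T_k\to TW$ is an isomorphism, and $j_k$ is smooth on $W$ by Lemma \ref{descent}.
\end{proof}

Lemmas \ref{orthogonal} and \ref{open} already give the resonance stated in the introduction, since $\lambda_1=\lambda_2$ for locally symmetric spaces of dimension at least three.

\begin{lemma}\label{curves}
Suppose that $d=2$ and $B\neq0$. Then a typical leaf $W$ has smooth local coordinates $u=(w,y)$ in which every $j_k$ is horizontally smooth.
\end{lemma}

\begin{proof}
By Lemma \ref{orthogonal}, $\dim B=1$ and $\lambda_1=\lambda_2=:\lambda$.

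\emph{The line $B$ is smooth along $W$.} Locally $B=g\circ j_0$ with $g$ smooth, by Lemma \ref{descent}. The restriction of $dg$ to the vertical space $B(x)$ depends neither on $g$ nor on the chart. It is therefore a measurable invariant homomorphism
$$B\to\operatorname{Hom}(B,S^2E^u/B).$$
The source has Lyapunov exponent $2\lambda$ and the target has exponent $0$, so this homomorphism vanishes almost everywhere. By continuity it vanishes on $W$, and Lemma \ref{descent}(2) shows that $B$ is smooth.

\emph{The line $B$ is spanned by a matrix of rank one.} All $s$-derivatives below are taken at $s=0$. By Lemmas \ref{prolong} and \ref{descent}(2), the $s$-derivatives of $U$ and $\rho$ of order $k$ are locally smooth functions of $j_{k-1}$. From the formula in Lemma \ref{jacobian} we deduce that
\begin{equation}\label{drop}
\text{the $s$-derivatives of $U$ and $J$ of order $k$ are smooth functions of $j_{k-1}$.}
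\end{equation}
Let $A_1(u)$ be a smooth generator of $B$. By Lemma \ref{descent}(2) again,
$$A(u,0)=A_0(u)+c(u)A_1(u)$$
with $A_0$ smooth and $c$ H\"older. Differentiating \eqref{volume} once gives $\operatorname{div}A=\nabla_sJ$ in the sense of distributions. So $A_1\nabla c$ is a smooth function of $(u,c)$. If $A_1$ were invertible at some point, a bootstrap would show that $c$ is smooth near that point, and $B$ would vanish there. Hence $A_1$ has rank one.

Choose coordinates $u=(w,y)$ in which $B$ is spanned by $\partial_w\otimes\partial_w$, and extend them to an adapted chart.

\emph{The jets are horizontally smooth.} Since $A=\partial_sU$ is symmetric, the component $\dot A$ of an element of $B_k$ is the Hessian of a homogeneous polynomial of degree $k+2$. By Lemma \ref{prolong} we have $\dot A_{12}=\dot A_{22}=0$, so this polynomial is a multiple of $s_1^{k+2}$. By Lemma \ref{descent}(2), every coordinate of $j_k$ other than
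$$c_k:=\partial_{s_1}^kA_{11}=\partial_{s_1}^{k+1}U_1$$
is locally a smooth function of $j_{k-1}$.

We argue by induction on $k\geq0$, assuming that $j_{k-1}$ is horizontally smooth. Apply $\partial_{s_1}^{k+1}$ to \eqref{volume}. The terms of the integrand which contain a derivative of $U$ or $J$ of order $k+1$ are
$$c_k\,\partial_w\varphi+(\partial_{s_1}^kA_{21})\,\partial_y\varphi+(\partial_{s_1}^{k+1}J)\,\varphi.$$
Using \eqref{drop}, we obtain the distributional equation
\begin{equation}\label{ode}
\partial_wc_k=\Psi(j_{k-1},c_k)+\sum_{|\gamma|\leq k+1}\partial_u^\gamma g_\gamma,
\end{equation}
where $\Psi$ is smooth and the $g_\gamma$ are smooth functions of $j_{k-1}$. In particular the $g_\gamma$ are horizontally smooth.

Let $\beta\in(0,1)$ be a H\"older exponent of $c_k$. Suppose that $c_k$ is $C^r$ in $w$, locally uniformly in $y$, for some non-integer $r$. This holds for $r=\beta$. Then $\Psi(j_{k-1},c_k)$ has the same regularity. Mollify \eqref{ode} in the variable $y$ at scale $\varepsilon$. This changes $c_k$ by $O(\varepsilon^\beta)$, and every $w$-derivative of the mollified sum is $O(\varepsilon^{-k-1})$. So for $m>r+1$,
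$$\Delta_\delta^mc_k=O\big(\varepsilon^\beta+\delta^{r+1}+\delta^m\varepsilon^{-k-1}\big).$$
Taking $\varepsilon=\delta^{(r+1)/\beta}$ and $m$ large, we find that $c_k$ is $C^{r+1}$ in $w$. Thus $c_k$, and with it $j_k$, is horizontally smooth.
\end{proof}

\subsection*{Proof of the main theorem}
In both cases it is enough to show that $M$ is locally symmetric. Indeed, negatively curved symmetric spaces of non-constant curvature have even dimension and are exactly $1/4$-pinched. By Lemma \ref{open} we may assume that $B\neq0$.

\begin{proof}[Proof of Theorem \ref{main}(a)]
Let $(w,y)$ be the coordinates from Lemma \ref{curves}, defined on an open set $O\subset W$. We view $O$ as a subset of $\partial X\cong S^2$. The translates $\gamma O$, $\gamma\in\Gamma$, cover $\partial X$ and carry coordinates $(w_\gamma,y_\gamma)$. By Lemma \ref{propagate}, on $\gamma O\cap\gamma'O$ the coordinates $(w_\gamma,y_\gamma)$ and all the jets $j_k$ along $\gamma W$ are horizontally smooth functions of $(w_{\gamma'},y_{\gamma'})$.

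Suppose that $\partial y_\gamma/\partial w_{\gamma'}$ vanishes identically for all $\gamma,\gamma'$. Then each $y_\gamma$ is locally a function of $y_{\gamma'}$, so the charts define a topological foliation of $S^2$ by curves. There is no such foliation \cite{Kneser}.

Hence $\partial y_\gamma/\partial w_{\gamma'}\neq0$ on some nonempty open subset of $\gamma W$. There, the horizontal curves of the two charts form transverse continuous foliations with uniformly smooth leaves, and every $j_k$ is uniformly smooth along both. By (J), every $j_k$ is smooth on this open set. Lemma \ref{open} concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(b)]
The flow expands $E^u$ at rates between $1$ and $\kappa$. Since $\kappa<2$, the bundles $E^s$ and $E^u$ are $C^1$ \cite{HP}. For the same reason the unstable leaves carry invariant smooth affine structures, each isomorphic to $\R^d$, which vary continuously in the $C^\infty$ topology \cite{KS16}.

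For $x,y$ on a common strong stable leaf, let $L_{xy}:E^u_x\to E^u_y$ be the derivative of the stable holonomy. For $x,y$ on a common strong unstable leaf, let $L_{xy}$ be affine parallel transport. These maps commute with the flow, and in a $C^1$ local trivialization they are within $O(d(x,y))$ of the identity.

We claim that $L_{xy}B(x)=B(y)$ whenever $x$ and $y$ belong to a certain invariant set of full measure. There is a set $K$ of measure greater than $1/2$ such that
$$\operatorname{dist}(L_{xy}B(x),B(y))\leq C\,d(x,y)$$
for nearby $x,y\in K$ on a common leaf. For stable leaves this is Lemma \ref{prolong}(2). For unstable leaves it holds because $B$ is a smooth function of $j_0$, which is now $C^1$. Two generic orbits visit $K$ simultaneously at arbitrarily large positive and negative times. The map $d\phi_t$ acts on the Grassmannians of $S^2E^u$ with Lipschitz constant $O(e^{2(\kappa-1)|t|})$, while the distance along the leaf decays like $e^{-|t|}$. Since $2(\kappa-1)<1$, the claim follows.

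Thus $B$ is parallel on typical leaves. Fix such a leaf $W\cong\R^d$. Let $G<\mathrm{GL}_d(\R)$ be the identity component of the stabilizer of $B$, and let $\mathfrak g$ be its Lie algebra. For another unstable leaf $W'$, and suitable origins, the stable holonomy is a $C^1$ diffeomorphism
$$f:\R^d\setminus\{0\}\to\R^d\setminus\{0\},\qquad f(z)\to0\ \text{ as }z\to\infty.$$
If $W'$ is typical, the claim and the connectedness of $\R^d\setminus\{0\}$ give
\begin{equation}\label{inclusion}
Df(z_0)^{-1}Df(z)\in G\qquad\text{for all }z_0,z.
\end{equation}
By continuity, \eqref{inclusion} holds for every $W'\neq W$. We normalize the chart on $W'$ so that $Df\in G$.

The group $G$ is irreducible, by an argument like that of \cite{Foulon94}. Suppose that it preserves a subspace $F$ with $0<\dim F<d$. Then $f$ maps each coset $z+F$ with $z\notin F$ into a coset of $F$. The image accumulates at $0$, so it lies in $F$. This is impossible, because $f$ is an open map.

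Next, $\mathfrak g$ contains no matrix of rank one. If it did, the commutant of $\mathfrak g$ would preserve a line, so $\mathfrak g$ would be absolutely irreducible. An irreducible complex linear Lie algebra containing a matrix of rank one is $\mathfrak{sl}_d$ or $\mathfrak{sp}_d$, possibly extended by the scalars \cite{GQS}. These algebras act irreducibly on $S^2\mathbb C^d$. But $B$ is a nonzero invariant subspace, and it is proper by Lemma \ref{orthogonal}.

Therefore no tangent space of $G$ contains a matrix of rank one. This means that the first order system $Df\in G$ has injective symbol, that is, it is elliptic. The difference quotients of $f$ satisfy a linear elliptic system with continuous coefficients. The interior $L^p$ estimates give $f\in W^{2,p}_{\mathrm{loc}}$ for all finite $p$, and the Schauder estimates then give $f\in C^\infty$. The bounds depend only on local bounds for $Df$ and its inverse and on the modulus of continuity of $Df$, so they are locally uniform in $W'$.

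It follows that the projection to $W$ along stable leaves is uniformly smooth along unstable leaves. It is constant along stable leaves, so by (J) it is a smooth submersion. The translates of its domain cover $\G$. Hence the stable foliation is smooth, and $M$ is locally symmetric by (R).
\end{proof}

\end{document}
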